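\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{\Large\bf Boundary Clusters and the Scalar Curvature Problem\\ on the Four Dimensional Half Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bf Abstract.}
We prove an Euler--Hopf criterion for prescribing the scalar curvature $K$ on $S^4_+$ with minimal boundary. It applies to an open and dense set of positive $C^2$ functions, with no sign condition on the normal derivative of $K$. Each boundary critical point contributes an integer factor, which counts clusters of bubbles and depends on the size of the normal derivative. We also prove a uniform energy bound for the subcritical approximation, a compactness theorem, and a weighted counting formula for the solutions.\par}

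\section{Introduction and the Main Results}

A basic question of conformal geometry is which functions occur as the scalar curvature of a metric, in a given conformal class, for which the boundary is minimal. On the standard half sphere $S^4_+=\{x\in S^4: x_5>0\}$, with outward normal $\nu$ and prescribed curvature $6K$, it leads to
\[
(1)\qquad Lu:=-\Delta u+2u=Ku^3,\quad u>0\ \text{ in }S^4_+,\qquad \partial_\nu u=0\ \text{ on }\partial S^4_+ .
\]
Throughout, $K\in C^2(\overline{S^4_+})$ is positive and $K_1$ is its restriction to the boundary.

Index counting criteria are known on $S^3$ \cite{BaC}, on $S^4$ \cite{BCCH,Li2} and on $S^3_+$ \cite{Li,DMO}. On $S^4_+$, Ben Ayed, El Mehdi and Ould Ahmedou \cite{BEO} obtained one when $\partial_\nu K<0$ at every critical point of $K_1$. This hypothesis excludes boundary concentration, and it is also made in \cite{CE}. Ben Ayed, Ghoudi and Ould Bouh \cite{BGO} allow boundary concentration, under an additional condition on $K_1$ which makes all blow up points isolated simple (see the account in \cite{AB1}). For $n\ge5$, Ahmedou and Ben Ayed \cite{AB2,AB3} discovered that several bubbles can cluster at one boundary point of $S^n_+$, and that boundary blow up can have a nonzero weak limit. They point out in \cite{AB1} that the usual counting formulae fail already for $n=4$ under nondegeneracy assumptions alone.

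Here we find the formula that holds for generic $K$ on $S^4_+$. The special feature of dimension four is that three effects have the same order: the normal derivative of $K$, the interaction inside a cluster, and the interaction with the weak limit.

We need some notation. Distances are measured in $\R^5$, and $\bar y$ is the reflection of $y$ in the equator. Let $\cY$ be the set of critical points of $K$ in $S^4_+$. For $\emptyset\neq Y\subset\cY$, let $\rho(Y)$ be the least eigenvalue of the matrix $M(Y)$ of \cite{BEO}, whose entries are
\[
M_{yy}=\frac{-\Delta K(y)}{3K(y)^2}-\frac{8}{K(y)|y-\bar y|^2},\qquad
M_{yy'}=\frac{-8}{\sqrt{K(y)K(y')}}\Big(\frac1{|y-y'|^2}+\frac1{|y-\bar y'|^2}\Big).
\]
When $\cY$ consists of finitely many nondegenerate points, set
\[
\cI(K)=1+\sum_{Y:\ \rho(Y)>0}(-1)^{|Y|+\sum_{y\in Y}\ind(K,y)} .
\]

Next let $b\in\R$, and let $Q$ be an invertible symmetric $3\times3$ matrix. On the set $\Omega_m$ of all $(s,\xi)\in(0,\infty)^m\times(\R^3)^m$ with distinct $\xi_i$, define
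\[
F_m(s,\xi)=\sum_{i}\Big(bs_i-\log s_i-\frac12Q\xi_i\cdot\xi_i\Big)-\sum_{i<j}\frac{s_is_j}{|\xi_i-\xi_j|^2}.
\]
The critical points of $F_m$ are the solutions for $t=1$ of
\[
(E_t)\qquad s_i\Big(b-\sum_{j\ne i}\frac{s_j}{|\xi_i-\xi_j|^2}\Big)=t,\qquad
Q\xi_i=2\sum_{j\neq i}s_is_j\frac{\xi_i-\xi_j}{|\xi_i-\xi_j|^4}\qquad(1\le i\le m).
\]
We call $(b,Q)$ \emph{resonant} if $(E_0)$ has a solution in $\Omega_m$ for some $m\ge1$. For instance, $b=0$ is resonant. For nonresonant $(b,Q)$, Lemma \ref{l:cl} shows that the integers
\[
\chi_m=\frac1{m!}\deg(\nabla F_m,\Omega_m,0),\qquad P(b,Q)=1+\sum_{m\ge1}(-1)^m\chi_m
\]
are well defined, and that the sum is finite. We put $\chi_0=1$.

Let $\cZ$ be the set of critical points $z$ of $K_1$ with $\partial_\nu K(z)\ge0$. For $z\in\cZ$, and for $\omega$ equal to $0$ or to a solution of (1), put
\[
Q_z=\frac{D^2K_1(z)}{K(z)},\qquad b_z(\omega)=\frac{\partial_\nu K(z)}{4\sqrt3\,K(z)}-\sqrt{\frac{3K(z)}2}\ \omega(z),\qquad P_z(\omega)=P(b_z(\omega),Q_z).
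\]
We say that $K$ satisfies condition $(\mathbf N)$ if
\begin{itemize}
\item every $z\in\cZ$ is a nondegenerate critical point of $K_1$, and $(b_z(0),Q_z)$ is nonresonant;
\item every $y\in\cY$ is nondegenerate, and $\rho(Y)\ne0$ for all nonempty $Y\subset\cY$.
\end{itemize}
In this case $\cY$ and $\cZ$ are finite.

\begin{thm}\label{t:ex}
Condition $(\mathbf N)$ is open and dense among positive functions in $C^2(\overline{S^4_+})$. If $K$ satisfies $(\mathbf N)$ and
\[
\cI(K)\prod_{z\in\cZ}P_z(0)\neq0,
\]
then Problem $(1)$ has a solution.
\end{thm}

The main theorem of \cite{BEO} is the case $\cZ=\emptyset$. The new factors have the following properties.

\begin{thm}\label{t:P}
Let $0<q_1\le\dots\le q_k$ be the positive eigenvalues of $Q$, with $q_1=\infty$ if $k=0$.
\begin{itemize}
\item[(i)] If $b<0$, then $(b,Q)$ is nonresonant and $P=1$.
\item[(ii)] Suppose $b>0$, $q_1>2\sqrt2\,b^2$, and $4b^2$ is not an eigenvalue of $Q$. Let $l$ be the number of $q_j$ below $4b^2$. Then $(b,Q)$ is nonresonant and
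\[
P=1-(-1)^k+\tfrac12\big(1-(-1)^l\big).
\]
\item[(iii)] If $k=1$ and $m\geq1$, then $\chi_m=(-1)^m$ for all large nonresonant $b$. Thus clusters of every size contribute.
\end{itemize}
\end{thm}

\begin{cor}\label{c:ex}
Suppose that the second part of $(\mathbf N)$ holds. Suppose that each $z\in\cZ$ is nondegenerate with $\partial_\nu K(z)>0$, and put $\beta_z=(\partial_\nu K(z))^2/(12K(z))$. Assume for each $z\in\cZ$ that the positive eigenvalues of $D^2K_1(z)$ exceed $\beta_z/\sqrt2$ and differ from $\beta_z$, and that at least one of the intervals $(0,\infty)$, $(0,\beta_z)$ contains an odd number of them. If $\cI(K)\ne0$, then $(1)$ has a solution.
\end{cor}

For an example, take $K=1+\varepsilon K_0+\sqrt\varepsilon\,\psi$. Here $K_0$ is Morse on the boundary, with a critical point $z$ whose Hessian has eigenvalues $-1,1,2$. The function $\psi$ vanishes on the boundary, $\partial_\nu\psi(z)=\sqrt{15}$, and $\partial_\nu\psi<0$ at the other boundary critical points. Take $\varepsilon$ small and perturb $K$ slightly in the interior to make it Morse. Then all $M_{yy}$ are negative, so $\cI(K)=1$. Also $\cZ=\{z\}$ and $P_z(0)=1$, so (1) is solvable. A count of single bubbles would give the factor $0$.

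Our other results concern the whole set of solutions. Let $(1_\tau)$ be Problem (1) with exponent $p=3-\tau$ in place of $3$.

\begin{thm}\label{t:en}
Assume only that every $z\in\cZ$ is a nondegenerate critical point of $K_1$. Then there are $\tau_0,C>0$ such that $\|u\|_{H^1}\le C$ for every solution $u$ of $(1_\tau)$ with $0\le\tau\le\tau_0$.
\end{thm}

The analogous statement is false for $n\ge5$ \cite{AB2}. For a solution $\omega$ of (1), let $\ind\omega$ be the number of negative Neumann eigenvalues of $L-3K\omega^2$. We call $\omega$ nondegenerate if $0$ is not an eigenvalue.

\begin{thm}\label{t:co}
Assume $(\mathbf N)$, and assume that $(b_z(\omega),Q_z)$ is nonresonant for every solution $\omega$ of $(1)$ and every $z\in\cZ$. Then the set of solutions is compact in $C^2$. If moreover all solutions are nondegenerate, then
\begin{equation}\label{e:count}
\sum_{\omega\ \mathrm{solves}\ (1)}(-1)^{\ind\omega}\prod_{z\in\cZ}P_z(\omega)=-\,\cI(K)\prod_{z\in\cZ}P_z(0).
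\end{equation}
All these hypotheses hold for a dense set of positive $K\in C^2(\overline{S^4_+})$.
\end{thm}

We do not treat resonant data, and we have no closed formula for $P$ outside the ranges of Theorem \ref{t:P}(i),(ii). Theorem \ref{t:ex} gives no information when a factor vanishes, as it does at a local maximum of $K_1$ with $\partial_\nu K>0$.

The general scheme, subcritical approximation followed by a degree count, is that of Schoen and Li \cite{Li2}. The selection of concentration points and the use of a radius of influence are adapted from Druet and Hebey \cite{DH}. The reduction follows \cite{BC,BLR}. The function $F_m$ is a four dimensional counterpart of the Kirchhoff--Routh function of \cite{AB2}, in which the scales no longer decouple from the positions. Since blow up points need not be isolated, the main analytic task is to bound the number of bubbles. We show that each bubble of a cluster adds a fixed amount to the regular part of the solution at the innermost one, and that this regular part is bounded.

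Section 2 fixes the framework and studies $(E_t)$. Section 3 contains the blow up analysis. In Section 4 we expand the functional and compute local degrees. The theorems are proved in Section 5.

\section{General Framework and the Cluster Equations}

We extend $K$ and $u$ evenly to $S^4$, so that $K$ is Lipschitz. Let $\cH$ be the space of even functions in $H^1(S^4)$, with $\langle u,v\rangle=\int_{S^4}uLv$. The critical points of
\[
I_\tau(u)=\frac12\|u\|^2-\frac1{p+1}\int_{S^4}Ku_+^{p+1},\qquad u\in\cH,
\]
are $0$ and the solutions of $(1_\tau)$. The latter belong to $C^{2,\alpha}(S^4)$. The Green's function of $L$ on $S^4$ is $G(x,y)=(4\pi^2|x-y|^2)^{-1}$.

By \emph{flat coordinates at $a$} we mean stereographic coordinates $x\in\R^4$ centered at $a$, in which the metric is $\varphi^2|dx|^2$ with $\varphi=(1+|x|^2/4)^{-1}$. If $a$ is on the equator, we take the half sphere to be $\{x_4>0\}$. In these coordinates $v=\varphi u$ solves
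\[
-\Delta v=\hat Kv^p,\qquad \hat K=K\varphi^\tau .
\]
The bubble $\delta_{a,\mu}$ is defined by $\varphi\,\delta_{a,\mu}=\sqrt8\,\mu/(\mu^2+|x|^2)$. It satisfies $L\delta=\delta^3$ and
\[
\int\delta^4=S:=\frac{32\pi^2}3,\qquad \int\delta^3=\Big(\frac{3S}{\sqrt8}+o(1)\Big)\mu\quad(\mu\to0).
\]
We have $\int_{\R^4}(1+|x|^2)^{-3}=\pi^2/2$ and $\int_{\R^4}(1+|x|^2)^{-4}=\pi^2/6$. For the probability measure proportional to $(1+|x|^2)^{-4}dx$,
\begin{equation}\label{e:mom}
\text{the mean of }|x_4|\text{ is }\tfrac12,\qquad\text{the mean of }x_\alpha x_\beta\text{ is }\tfrac12\delta_{\alpha\beta}.
\end{equation}
By \cite{CGS}, every positive solution of $-\Delta V=cV^3$ in $\R^4$, $c>0$, has the form $\sqrt{8/c}\,\mu/(\mu^2+|x-x_0|^2)$. In particular it has exactly one critical point, which is nondegenerate.

\begin{lem}\label{l:cl}
(i) Let $(s,\xi)\in\Omega_m$ solve $(E_t)$ with $t\ge0$. Then $b\geq0$, all $\xi_i$ lie in the positive eigenspace of $Q$, and
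\[
s_i\le b|\xi_i-\xi_j|^2\ \ (j\neq i),\qquad |Q\xi_i|^2\le4b^3s_i,\qquad m\le1+16b^4/q_1^2 .
\]
(ii) The set of $(b,Q)$ for which $(E_0)$ has a solution with at most $m$ points is closed. Outside this set, the critical set of $F_m$ is compact, locally uniformly in $(b,Q)$.

\noindent(iii) For fixed $Q$, a bounded interval contains only finitely many resonant $b$.
\end{lem}

\begin{proof}
(i) The first equation gives $\sum_{j\ne i}s_j|\xi_i-\xi_j|^{-2}\le b$ for all $i$. This gives $b\ge0$ and the first bound. The second equation then gives $|Q\xi_i|\le2s_i\,b\sqrt{b/s_i}$.

Let $e$ be an eigenvector of $Q$ with negative eigenvalue. At an index maximizing $\xi_i\cdot e$ we have $Q\xi_i\cdot e\ge0$, so $\xi_i\cdot e\le0$. The same holds for $-e$. Hence all $\xi_i$ are orthogonal to $e$.

If $k=0$, this forces $m=1$. Otherwise let $\xi_1$ be closest to the origin. For $j\neq 1$ we have $|\xi_j-\xi_1|\le2|\xi_j|$ and $s_j\ge q_1^2|\xi_j|^2/(4b^3)$. Therefore $b\ge(m-1)q_1^2/(16b^3)$.

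(ii) Consider solutions of $(E_t)$, $t\in\{0,1\}$, for a convergent sequence of pairs $(b,Q)$. The system is invariant under $(s,\xi,t)\mapsto(\lambda s,\sqrt\lambda\,\xi,\lambda t)$. If $t=0$ or $\max s_i\to\infty$, we normalize $\max s_i=1$. By (i), the $\xi_i$ are bounded, and a point with $s_i\ge c$ stays away from all the others. Passing to the limit and discarding the indices with $s_i\to0$, we obtain a solution of $(E_0)$. In the remaining case $1/b\le s_i\le C$, and (i) gives compactness in $\Omega_m$.

(iii) Let $R=\frac12\sum Q\xi_i\cdot\xi_i+\sum_{i<j}s_is_j|\xi_i-\xi_j|^{-2}$. A solution of $(E_0)$ is a critical point of $b\sum s_i-R$. By homogeneity this function vanishes there. So $b$ is a critical value of the rational function $R/\sum s_i$ on $\Omega_m$. The set of critical values is semialgebraic and has measure zero, so it is finite. By (i), only finitely many $m$ matter.
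\end{proof}

Permutations act freely on $\Omega_m$. An invariant Morse perturbation of $F_m$ therefore shows that $\chi_m$ is an integer. By (i) and (ii), the resonant set is closed and $P$ is locally constant outside it.

\section{Blow up Analysis}

In this section the points of $\cZ$ are nondegenerate. We consider a sequence of solutions $u$ of $(1_\tau)$ with $\tau\ge0$, $\tau\to0$ and $\max u\to\infty$. No energy bound is assumed. We omit the index of the sequence and pass to subsequences freely.

Put $\ell(x)=u(x)^{-(p-1)/2}$. Let $a_1$ be a maximum point of $u$. Given $a_1,\dots,a_j$, let $a_{j+1}$ maximize $u$ among the critical points $x$ such that $u(x)\ge1$ and $|x-a_i|\ge\ell(x)$ for all $i\le j$. For each $u$ this process stops. Write
\[
u_i=u(a_i),\qquad\ell_i=\ell(a_i),\qquad d_i=\min\big(1,\min_{j\ne i}|a_i-a_j|\big).
\]
Then $d_i\ge\ell_i$, and
\begin{equation}\label{e:greedy}
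\nabla u(x)=0,\ u(x)\ge1\quad\Longrightarrow\quad u_j\ge u(x)\ \text{ and }\ |x-a_j|<\ell(x)\ \text{ for some }j .
\end{equation}

\begin{lem}\label{l:D}
The function $D(x)=\min_j(\ell_j+|x-a_j|)$ satisfies $u^{p-1}\le CD^{-2}$ on $S^4$. In particular,
\begin{equation}\label{e:iso}
u^{p-1}\le C(\ell_i+|x-a_i|)^{-2}\qquad\text{on }B(a_i,d_i/2).
\end{equation}
\end{lem}

\begin{proof}
Suppose that the maximum of $D/\ell$, attained at $y$, tends to infinity. Then $\ell(y)\to0$. As $D$ is $1$-Lipschitz, $u\le(1+o(1))u(y)$ on $B(y,R\ell(y))$ for every $R$. After rescaling, $u$ converges in $C^2_{loc}$ to a bubble. So $u$ has a critical point $x$ with $|x-y|+\ell(x)\le C\ell(y)$. By \eqref{e:greedy}, $D(x)\le2\ell(x)$. Hence $D(y)\le C\ell(y)$, a contradiction. Finally, $D\ge\frac13(\ell_i+|x-a_i|)$ on $B(a_i,d_i/2)$.
\end{proof}

Set $\mu_i=(8/K(a_i))^{1/2}\ell_i$ and $A_i=u_i\mu_i^2$. Thus $A_i$ is comparable to $u_i^{\tau-1}$. In flat coordinates at $a_i$, let $r_i$ be the largest $r\le d_i/4$ such that
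\begin{equation}\label{e:up}
v(x)\le\frac{2A_i}{\mu_i^2+|x|^2}\qquad\text{for }|x|\le r .
\end{equation}
Let $B_i=\{|x|\le r_i\}$ and $\gamma_i=A_i/r_i^2$. The balls $B_i$ are disjoint. By \eqref{e:iso} and gradient estimates,
\[
r_i\ge c\ell_i,\qquad\gamma_i\le Cu_i,\qquad\int_{B_i}Ku^p\ge cA_i .
\]
For $r\le r_i$ define the regular part
\[
H_{i,r}(x)=\frac1{4\pi^2}\int_{|y|>r}\frac{\hat Kv^p(y)}{|x-y|^2}\,dy,\qquad H_i=H_{i,r_i}.
\]
It is positive and harmonic in $\{|x|<r\}$, and it is at most $v$. Also, $H_{i,r}(0)$ is the integral of $G(a_i,\cdot)Ku^p$ over the complement of that ball in $S^4$. Therefore
\begin{equation}\label{e:H}
c\sum_{j\ne i}\frac{A_j}{|a_i-a_j|^2}\le H_i(0)\le2\gamma_i,\qquad|\nabla H_i(0)|\le C\gamma_i/r_i .
\end{equation}

Indices may vary along the sequence. We call $i$ \emph{regular} if $d_i/\ell_i\to\infty$. If instead $d_i\le C\ell_i$, then $\gamma_i\ge cu_i$. For a regular index, \eqref{e:iso} and \cite{CGS} give
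\begin{equation}\label{e:conv}
v(\mu_ix)/u_i\to(1+|x|^2)^{-1}\quad\text{in }C^2_{loc}(\R^4),\qquad\text{and so}\qquad r_i/\mu_i\to\infty .
\end{equation}

\begin{lem}\label{l:poh}
Let $i$ be regular, $r\le r_i$ and $r/\mu_i\to\infty$. Let $[f]$ be the mean of $f$ on $\{|x|<r\}$ with respect to $\hat Kv^{p+1}dx$. Then
\begin{align}
\tau+[x\cdot\nabla\log\hat K]&=-12H_{i,r}(0)/u_i+o(\mu_i^2/r^2),\label{e:dil}\\
[\nabla\log\hat K]&=-12\nabla H_{i,r}(0)/u_i+o(\mu_i^2/r^3).\label{e:tra}
\end{align}
Moreover, if $r_i<d_i/4$, then $H_i(0)\ge c\gamma_i$.
\end{lem}

\begin{proof}
By \eqref{e:iso} and Harnack's inequality, \eqref{e:up} holds for $|x|\le7r/4$ with a larger constant. Let $w(x)=r^2v(rx)/A_i$. By \eqref{e:conv} and dominated convergence, $-\Delta w$ tends to $4\pi^2$ times the Dirac mass in $\{|x|<7/4\}$. It tends to $0$ locally uniformly away from the origin. Green's formula gives
\[
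w\to|x|^{-2}+h\qquad\text{in }C^1_{loc}(\{0<|x|<7/4\}).
\]
Here $h\ge0$ is harmonic in $\{|x|<7/4\}$, and it is the limit of $r^2H_{i,r}(r\,\cdot)/A_i$ in the unit ball. If $r=r_i<d_i/4$, equality holds in \eqref{e:up} at a point with $|x|=r_i$. Then $h=1$ at a point of the unit sphere, so $h(0)\ge c$.

The Pohozaev identities, valid for Lipschitz $\hat K$, are
\begin{align*}
\int_{|x|<r}\frac{\tau\hat K+x\cdot\nabla\hat K}{p+1}\,v^{p+1}&=\int_{|x|=r}\Big(r(\partial_rv)^2-\frac r2|\nabla v|^2+v\,\partial_rv+\frac{r\hat Kv^{p+1}}{p+1}\Big),\\
\int_{|x|<r}\frac{\nabla\hat K}{p+1}\,v^{p+1}&=\int_{|x|=r}\Big(\partial_rv\,\nabla v-\frac12|\nabla v|^2\frac xr+\frac{\hat Kv^{p+1}}{p+1}\frac xr\Big).
\end{align*}
By the convergence of $w$, the right sides equal
\[
-4\pi^2A_i^2r^{-2}(h(0)+o(1))\qquad\text{and}\qquad-4\pi^2A_i^2r^{-3}(\nabla h(0)+o(1)).
\]
Since $\int_{|x|<r}\hat Kv^{p+1}=(\frac{4\pi^2}3+o(1))u_i^2\mu_i^2$, the lemma follows.
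\end{proof}

By \eqref{e:up}, \eqref{e:conv} and \eqref{e:mom}, we also have
\begin{equation}\label{e:means}
[x]=o(\mu_i),\qquad[|x_4|]=\tfrac12\mu_i+o(\mu_i),\qquad[x_\alpha x_\beta]=\tfrac12\mu_i^2\delta_{\alpha\beta}+o(\mu_i^2).
\end{equation}

\begin{lem}\label{l:gam}
We have $\max_i\gamma_i\le C$.
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{e:key}
j\text{ regular and }\gamma_j\to\infty\quad\Longrightarrow\quad H_j(0)=o(\gamma_j)\ \text{ and }\ r_j=d_j/4 .
\end{equation}
Indeed, if $H_j(0)\ge c\gamma_j$, then \eqref{e:dil} gives $\tau+\mu_j^2/r_j^2\le C\mu_j$. Hence $u_j^\tau\to1$, so $u_j\mu_j\le C$ and $\gamma_j=u_j\mu_j^2/r_j^2\le C$. This is a contradiction. The equality $r_j=d_j/4$ follows from Lemma \ref{l:poh}.

Now let $i$ maximize $\gamma_i$, and suppose that $\gamma_i\to\infty$. Then $u_i\to\infty$ and $r_i\to0$. Fix $R$, and let $j\ne i$ satisfy $|a_j-a_i|\le Rr_i$. By \eqref{e:H},
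\[
2\gamma_j\ge H_j(0)\ge c_R\gamma_i\ge c_R\gamma_j .
\]
By \eqref{e:key}, $j$ is not regular along any subsequence. So $u_j\le C_R\gamma_j$, and we obtain
\begin{equation}\label{e:nb}
u_j\le C_Ru_i\qquad\text{whenever }|a_j-a_i|\le Rr_i .
\end{equation}

If $i$ is regular, then by \eqref{e:key} its nearest neighbor $a_j$ is at distance $4r_i$. By \eqref{e:key} and \eqref{e:H}, $A_j=o(A_i)$. This means $u_j/u_i\to\infty$, contrary to \eqref{e:nb}.

If $d_i\le C\ell_i$, then \eqref{e:nb} gives $D\ge c_R\ell_i$ on $B(a_i,R\ell_i)$ for every $R$. By Lemma \ref{l:D}, $u$ rescaled by $\ell_i$ converges in $C^2_{loc}$ to a bubble. The point $a_i$ and its nearest neighbor give two distinct critical points of this bubble, which is impossible.
\end{proof}

We call $i$ \emph{concentrating} if $u_i\to\infty$.

\begin{pro}\label{p:bd}
The number of points $a_i$ is bounded. A concentrating index is regular and satisfies
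\begin{equation}\label{e:sc}
\tau\le C\mu_i,\qquad u_i\mu_i=(8/K(a_i))^{1/2}+o(1),\qquad r_i\ge c\sqrt{\mu_i},
\end{equation}
together with one of the following:
\begin{itemize}
\item[(a)] $a_i$ is on the equator, and $|a_i-z|\le C\sqrt{\mu_i}$ for some $z\in\cZ$;
\item[(b)] $\bar a_i\neq a_i$ is also a selected point, $r_i\ge c$, $|\nabla K(a_i)|\le C\mu_i$, and $\tau\le C\mu_i^2$.
\end{itemize}
Outside the balls $B_i'=\{|x|\le c\sqrt{\mu_i}\}\subset B_i$, with $i$ concentrating, we have $u\le C$. Finally, $\|u\|\le C$.
\end{pro}

\begin{proof}
Let $i$ be concentrating. It is regular by Lemma \ref{l:gam}. We have $\mu_i^2/r_i^2=\gamma_i/u_i\le C/u_i\le C\mu_i$. Then \eqref{e:dil} gives $\tau\le C\mu_i$. Hence $u_i^\tau\to1$, and \eqref{e:sc} follows. In particular $A_i$ is comparable to $\mu_i$.

\emph{Points on the equator.} The tangential derivatives of $K$ are Lipschitz. So \eqref{e:tra} and \eqref{e:H} give $|\nabla K_1(a_i)|\le C\sqrt{\mu_i}$. Thus $a_i$ tends to a critical point $z$ of $K_1$, and by \eqref{e:means}
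\begin{equation}\label{e:ridge}
[x\cdot\nabla\log\hat K]=-\frac{\partial_\nu K(z)}{2K(z)}\,\mu_i+o(\mu_i).
\end{equation}
Now \eqref{e:dil} shows that $\partial_\nu K(z)\ge0$. So $z\in\cZ$, and nondegeneracy gives (a).

\emph{Points off the equator.} By \eqref{e:conv} and symmetry, $\bar a_i$ is the only critical point of $u$ in $B(\bar a_i,\ell_i)$. By \eqref{e:greedy} it is a selected point. Hence $d_i\le|a_i-\bar a_i|$, and $B_i$ does not meet the equator. So $K$ is $C^2$ on $B_i$. From \eqref{e:tra} and then \eqref{e:dil} we get
\begin{equation}\label{e:int}
|\nabla K(a_i)|\le C(\mu_i+\mu_i^2/r_i^3),\qquad\tau+12H_i(0)/u_i\le C\mu_i^2+o(\mu_i^2/r_i^2).
\end{equation}
Choose $i$ with minimal $r_i$ among all selected points off the equator, and suppose that $r_i\to0$. Then $i$ is concentrating, and \eqref{e:int} gives $H_i(0)=o(\gamma_i)$. By Lemma \ref{l:poh}, its nearest neighbor $a_j$ is at distance $4r_i$.

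If $a_j$ is on the equator, then $|a_i-\bar a_i|\le8r_i$. The term of $\bar a_i$ in \eqref{e:H} then gives $H_i(0)\ge c\gamma_i$, a contradiction. Otherwise $r_j\le d_j/4\le r_i$. So $r_j=r_i$, and $H_j(0)=o(\gamma_j)$ as well. Then \eqref{e:H} gives both $A_j=o(A_i)$ and $A_i=o(A_j)$, again a contradiction. Hence $r_i\ge c$ for all points off the equator. Their number is bounded, and (b) follows.

\emph{The number of points on the equator.} The concentrating index above was arbitrary. So there are constants $T,C$ such that, far enough along the sequence, every equatorial point with $u_j\ge T$ satisfies $|a_j-z|^2\le CA_j$ for some $z\in\cZ$. Suppose that $N$ points satisfy this with the same $z$, and let $a_i$ be the one closest to $z$. For the others, $|a_j-a_i|^2\le4|a_j-z|^2\le4CA_j$. Thus \eqref{e:H} and Lemma \ref{l:gam} give
\[
c(N-1)\le H_i(0)\le2\gamma_i\le C .
\]
The points with $u_j<T$ have $d_j\ge\ell_j\ge c$, so their number is bounded too.

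\emph{The pointwise bound.} Let $x\notin\bigcup B_j$. Let $a_i$ be the nearest selected point, and put $s=|x-a_i|\ge r_i/2$. By Lemma \ref{l:D} and Harnack's inequality, $u\ge cu(x)$ on $B(x,s/4)$. Since $Lu\ge0$, comparison with $cu(x)s^2G(x,\cdot)$ gives $u\ge cu(x)$ on $B(x,4s)$. This ball contains $\partial B_i$, where $u\le C\gamma_i\le C$. Hence $u(x)\le C$.

The bound on the rest of the complement of $\bigcup B_i'$ follows from \eqref{e:up} and \eqref{e:sc}. So does $\|u\|^2=\int Ku^{p+1}\le C$.
\end{proof}

Consequently $u$ converges weakly to some $\omega$, which is $0$ or a solution of (1). The convergence is $C^2$ away from the limits of the concentrating points.

To describe the blow up precisely, we define a \emph{type} to be a triple $(\omega,(m_z)_{z\in\cZ},Y)$. Here the $m_z\geq0$ are integers, and either $Y=\emptyset$, or $\omega=0$, $Y\subset\cY$ and $\rho(Y)>0$. Its parameter space is
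\[
\Theta=\prod_{z\in\cZ}\Omega_{m_z}\times\prod_{y\in Y}\big((0,\infty)\times\R^4\big).
\]
Given $\tau>0$, a point $\theta\in\Theta$ determines the following bubbles:
\begin{equation}\label{e:par}
\begin{aligned}
&m_z\text{ on the equator:}&&a_i=\exp_z(\sqrt\tau\,\xi_i),&&\mu_i=\tau s_i/\sqrt{12},&&K_i:=K(z);\\
&\text{one for each }y\in Y:&&a_i=\exp_y(\sqrt\tau\,\xi_y),&&\mu_i=\sqrt\tau\,s_y,&&K_i:=K(y);
\end{aligned}
\end{equation}
and the mirror images of the latter. Summing over all of them, we put
\[
U_\theta=\omega+\sum_iK_i^{-1/2}\delta_{a_i,\mu_i}\in\cH .
\]

\begin{pro}\label{p:class}
Assume $(\mathbf N)$, and assume that $(b_z(\omega),Q_z)$ is nonresonant for all $z\in\cZ$, where $\omega$ is the weak limit of $u$. Then, along a subsequence, $\tau>0$ and $\|u-U_\theta\|\to0$ for a fixed type and a sequence $\theta$ converging in $\Theta$. Moreover, if $m_z\geq1$, then $F_{m_z}$, formed with $(b_z(\omega),Q_z)$, has a critical point.
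\end{pro}

\begin{proof}
Only concentrating indices are considered. We saw in Lemma \ref{l:poh} that the measure $Ku^p$ on $B_j'$ has mass $(4\pi^2+o(1))A_j$, and that it concentrates within distance $o(\sqrt{\mu_j})$ of $a_j$.

\emph{The boundary.} Fix $z$, and let $\sigma$ be the largest $\mu_j$ with $a_j\to z$. By Proposition \ref{p:bd}, we may assume that
\[
\sqrt{12}\,\mu_j/\sigma\to s_j\geq0,\qquad\exp_z^{-1}(a_j)/\sqrt\sigma\to\xi_j,\qquad\tau/\sigma\to t\ge0 .
\]
Fix $i$ with $s_i>0$. Then $\xi_j\ne\xi_i$ for $j\neq i$, because $d_i\ge c\sqrt{\mu_i}$. We apply Lemma \ref{l:poh} on $B_i'$, that is, with $r=c\sqrt{\mu_i}$.

Outside $\bigcup B_j'$, the function $Ku^p$ is bounded and tends to $K\omega^3$. This region therefore contributes $\omega(z)+o(1)$ to $H_{i,r}(0)$, and $O(1)$ to its gradient. Adding the contributions of the balls $B_j'$, we get
\[
H_{i,r}(0)=\omega(z)+\sum_{j\ne i}\frac{A_j}{|a_i-a_j|^2}+o(1),\qquad
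\nabla H_{i,r}(0)=-2\sum_{j\ne i}A_j\frac{a_i-a_j}{|a_i-a_j|^4}+o(\sigma^{-1/2}),
\]
where the sums run over $a_j\to z$. By \eqref{e:sc}, $A_j/u_i=(1+o(1))\mu_i\mu_j$ and $12/u_i=(3\sqrt{2K(z)}+o(1))\mu_i$. Hence \eqref{e:dil}, \eqref{e:ridge} and the tangential part of \eqref{e:tra} become
\begin{align*}
\tau&=\mu_i\Big(\frac{\partial_\nu K(z)}{2K(z)}-3\sqrt{2K(z)}\,\omega(z)-12\sum_{j\ne i}\frac{\mu_j}{|a_i-a_j|^2}\Big)+o(\sigma),\\
\frac{\nabla K_1(a_i)}{K(z)}&=24\sum_{j\ne i}\mu_i\mu_j\frac{a_i-a_j}{|a_i-a_j|^4}+o(\sqrt\sigma).
\end{align*}
Thus the $(s_j,\xi_j)$ with $s_j>0$ solve $(E_t)$ for $(b_z(\omega),Q_z)$. Nonresonance gives $t>0$. Since $\tau\le C\mu_j$, all the $s_j$ are positive. This is the first line of \eqref{e:par}. Rescaling $t$ to $1$ gives a critical point of $F_{m_z}$.

\emph{The interior.} Suppose that case (b) of Proposition \ref{p:bd} occurs. The corresponding points converge to distinct points $y_i\in Y\cup\bar Y$, for some $Y\subset\cY$, and $|a_i-y_i|\le C\mu_i$. For such an index, $H_i(0)\le2\gamma_i\le C\mu_i$. This forces $\omega=0$. By \eqref{e:H}, it also makes all the interior $\mu_i$ comparable, say to $\mu$. The equatorial scales are $O(\tau)=O(\mu^2)$.

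Let $W$ be the complement of $\bigcup B_j'$. On $W$ the function $u$ is bounded, and it tends to $0$ almost everywhere. Since $G(x,\cdot)\in L^{3/2}$,
\[
\int_Wu^p\le\|u^{p-1}\|_{L^3(W)}\|u\|_{L^{3/2}}=o\Big(\int_{S^4}u^p\Big).
\]
So $\int_Wu^p=o(\mu)$, and $H_i(0)=\sum_{j\neq i}A_j|y_i-y_j|^{-2}+o(\mu)$, summed over interior indices. By \eqref{e:means},
\[
[x\cdot\nabla\log\hat K]=\frac{\Delta K(y_i)}{2K(y_i)}\mu_i^2+o(\mu^2).
\]
With $\vec\mu=(\mu_y)_{y\in Y}$, identity \eqref{e:dil} now reads
\[
\tau/K(y)=\tfrac32\,\mu_y\,(M(Y)\vec\mu)_y+o(\mu^2),\qquad y\in Y .
\]
The off-diagonal entries of $M(Y)$ are negative, so $\rho(Y)$ has a positive eigenvector. Pair it with $M(Y)\vec\mu$. If $\tau=o(\mu^2)$ we get $\rho(Y)=0$, which is excluded. So $\tau$ is comparable to $\mu^2$, and $\rho(Y)>0$. This is the second line of \eqref{e:par}.

Finally, $Ku^p-LU_\theta\to0$ in $L^{4/3}$ by dominated convergence. For this we use \eqref{e:up}, \eqref{e:conv} and \eqref{e:sc} in the balls $B_i'$, and $u\le C$ outside them. Hence $\|u-U_\theta\|\to0$.
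\end{proof}

\section{Expansion of the Functional and Local Degrees}

Fix a type. All estimates in this section are uniform for $\theta$ in compact subsets of $\Theta$. We write $\partial$ for a partial derivative in $\theta$, and $\Lambda=\tau|\log\tau|$. With $F_{m_z}$ formed from $(b_z(\omega),Q_z)$, and $\vec s=(s_y)_{y\in Y}$, let
\[
\Psi(\theta)=\sum_{z\in\cZ}\frac{F_{m_z}}{K(z)}+\frac32M(Y)\vec s\cdot\vec s-\sum_{y\in Y}\Big(\frac{2\log s_y}{K(y)}+\frac{D^2K(y)\xi_y\cdot\xi_y}{K(y)^2}\Big).
\]

\begin{lem}\label{l:exp}
As $\tau\to0$, the function $U=U_\theta$ satisfies
\[
\|\nabla I_\tau(U)\|\le C\Lambda,\qquad\|I_\tau''(U)\partial U\|\le C\tau^{-1/2}\Lambda,\qquad\partial\big(I_\tau(U)\big)=\tfrac S4\tau\big(\partial\Psi+o(1)\big).
\]
\end{lem}

\begin{proof}
Write $U=\sum V_j$, with $V_i=K_i^{-1/2}\delta_i$ and $V_0=\omega$; the term $V_0$ is omitted if $\omega=0$. Each $V_j$ lies between $c\tau$ and $C/\tau$, so $V_j^{\pm\tau}=1+O(\Lambda)$.

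Define $e_j$ by $KV_j^p=(1+e_j)LV_j$. Then $|e_0|\le C\tau$. We have $|e_i|\le C(\Lambda+|x-a_i|)$ for an equatorial bubble, and $|e_i|\le C(\Lambda+|x-a_i|^2)$ for an interior one. Direct integration gives
\begin{equation}\label{e:L2}
\|e_jV_j^2\|_{L^2}\le C\Lambda,\qquad\|V_jV_l\|_{L^2}\le C\Lambda\quad(j\ne l).
\end{equation}
For the second bound, use $\int\delta_j^2\delta_l^2\le C\varepsilon^2|\log\varepsilon|$ with $\varepsilon=\mu_j\mu_l/|a_j-a_l|^2=O(\tau)$, and $\int\delta_j^2\le C\mu_j^2|\log\mu_j|$. Recall that $\omega\neq0$ occurs only with equatorial bubbles.

The derivative $\partial U$ is a sum of one or two terms $Z=\partial V_i$. They satisfy $|Z|\le C\tau^{-1/2}V_i$ and $LZ=3K_iV_i^2Z$. Therefore
\[
|LU-KU^p|+\tau^{1/2}|LZ-pKU^{p-1}Z|\le C\sum_j(|e_j|+\tau)V_j^3+C\sum_{j\ne l}V_j^2V_l .
\]
By \eqref{e:L2} and H\"older's inequality, the right side is $O(\Lambda)$ in $L^{4/3}$. This proves the first two estimates.

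For the third, we use
\[
\Big|U^p-\sum_jV_j^p-pV_i^{p-1}\sum_{j\ne i}V_j\Big|\le C\sum_{j\ne i}\sum_{l\ne j}V_j^2V_l .
\]
Together with \eqref{e:L2} and the Cauchy--Schwarz inequality, this gives
\[
\langle\nabla I_\tau(U),Z\rangle=-K_i\int e_iV_i^3Z-3K_i\sum_{j\ne i}\int V_i^2V_jZ+O(\tau^{-1/2}\Lambda^2).
\]
Now $e_i=K/K_i-1-\tau\log V_i+O(\Lambda^2+\Lambda|K-K_i|)$. Also $\int|K-K_i|\delta_i^4\le C\tau$ and $\int\partial(\delta_i^4)=0$. Hence
\[
\langle\nabla I_\tau(U),Z\rangle=-\frac{\partial\int K\delta_i^4}{4K_i^2}+\frac{\tau\,\partial\int\delta_i^4\log\delta_i}{4K_i}-\frac1{\sqrt{K_i}}\sum_{j\ne i}\int V_j\,\partial(\delta_i^3)+o(\tau).
\]

We evaluate the three terms. A derivative in $a_i$ is an infinitesimal rotation $X$, which we transfer to the other factor of the integrand. For an equatorial bubble $X$ preserves the equator, so $XK$ is Lipschitz.

We have $\int(XK)\delta_i^4=S\,XK(a_i)+O(\mu_i)$, and the error is $o(\mu_i)$ for an interior bubble. The derivative $\mu_i\partial_{\mu_i}\int K\delta_i^4$ equals $\int(x\cdot\nabla K)\delta_i^4$ in flat coordinates, which \eqref{e:mom} evaluates. So $\partial\int K\delta_i^4=S\,\partial\tilde K_i+o(\tau)$, where
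\[
\tilde K_i=K(a_i)-\tfrac12\partial_\nu K(z)\mu_i\qquad\text{or}\qquad\tilde K_i=K(a_i)+\tfrac14\Delta K(y)\mu_i^2
\]
in the equatorial and interior cases respectively.

The integral $\int\delta_i^4\log\delta_i$ does not depend on $a_i$, and its derivative in $\log\mu_i$ is $-S+o(1)$.

Lastly, with $V_j$ held fixed,
\[
\int V_j\,\partial(\delta_i^3)=\frac{3S}{\sqrt8}\,\partial\big(\mu_iV_j(a_i)\big)+o(\tau).
\]
To see this, split the integral at distance $\frac12|a_i-a_j|$ from $a_i$, or at a fixed distance if $j=0$. Inside, replace $f=V_j$ or $f=\sqrt\tau XV_j$ by $f(a_i)$. For two bubbles at the same $z$ we have $|f|\le C$ and $|\nabla f|\le C\tau^{-1/2}$ there. So the inner error is $O(\tau^{3/2})$, and the outer part is $O(\tau^2)$. In all other cases $\mu_i\|f\|_{C^1}=O(\tau)$ in the inner region, and both errors are $o(\tau)$.

Altogether, up to $o(\tau)$, the quantity $\partial(I_\tau(U))$ equals
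\[
\frac S4\,\partial\Big\{-\sum_i\Big(\frac{\tilde K_i}{K_i^2}+\frac{\tau\log\mu_i}{K_i}+\frac{3\sqrt2\,\omega(a_i)\mu_i}{\sqrt{K_i}}\Big)-\sum_{i<j}\frac{12\mu_i\mu_j}{\sqrt{K_iK_j}\,|a_i-a_j|^2}\Big\}.
\]
Substituting \eqref{e:par} gives $\frac S4\tau\,\partial\Psi+o(\tau)$.
\end{proof}

Assume now that $\omega$ is nondegenerate or $0$, with $\ind0=0$, and that all $(b_z(\omega),Q_z)$ are nonresonant. The critical set of $\Psi$ is then compact. Indeed, Lemma \ref{l:cl} applies to each $F_{m_z}$, and the part of $\Psi$ involving $\vec s$ is strictly convex and proper because $\rho(Y)>0$.

Let $\cO\Subset\Theta$ be an open set which contains this critical set and is invariant under permutations within each cluster. Let $E_\theta\subset\cH$ be the orthogonal complement of the derivatives $\partial U_\theta$, and put
\[
\cN=\{U_\theta+w:\ \theta\in\cO,\ w\in E_\theta,\ \|w\|<\eta\}.
\]
Measure the parameters by $d\mu_i/\mu_i$ and $da_i/\mu_i$. In these units the first derivatives of $U_\theta$ are asymptotically orthogonal, with norms bounded above and below, and the second derivatives are bounded. Moreover, $\|U_\theta-U_{\theta'}\|$ is small only if $\theta'$ is close to a permutation of $\theta$.

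As in \cite[Proposition 7]{BC}, the implicit function theorem gives the following, for small $\eta$ independent of $\tau$. Up to permutations, $(\theta,w)$ are smooth coordinates on a neighborhood of $\overline\cN$. If $\|u-U_\theta\|\to0$ and $\theta\to\theta^*\in\cO$, then $u\in\cN$, and its coordinates tend to $(\theta^*,0)$.

\begin{pro}\label{p:deg}
For $\eta$ small and then $\tau$ small, $\nabla I_\tau\neq0$ on $\partial\cN$, and
\begin{equation}\label{e:loc}
\deg(\nabla I_\tau,\cN,0)=(-1)^{\ind\omega}\,(-1)^{|Y|+\sum_{y\in Y}\ind(K,y)}\prod_{z\in\cZ}(-1)^{m_z}\chi_{m_z}(b_z(\omega),Q_z).
\end{equation}
As $\tau\to0$, the parameters $\theta$ of the critical points in $\cN$ approach the critical set of $\Psi$.
\end{pro}

\begin{proof}
Let $n=|Y|+\sum m_z$. By \eqref{e:L2}, $pKU^{p-1}-3K\omega^2-3\sum\delta_i^2\to0$ in $L^2$. So, in operator norm,
\[
I_\tau''(U)=\mathrm{Id}-T_0-\sum_iT_i+o(1),\qquad T_0=L^{-1}(3K\omega^2\,\cdot),\quad T_i=L^{-1}(3\delta_i^2\,\cdot).
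\]
By conformal invariance, $T_i$ is unitarily equivalent on $H^1(S^4)$ to $6L^{-1}$, whose eigenvalues are $3,1,\frac12,\dots$. The first eigenspace is spanned by $\delta_i$, and the second by its five derivatives.

Each normalized eigenfunction of $T_j$ with nonzero eigenvalue is $O(V_j)$ pointwise. By \eqref{e:L2}, those belonging to different $j$ are asymptotically orthogonal. Approximating each $T_j$ by an operator of finite rank, we see that $\sum_jT_j$ is an orthogonal direct sum up to $o(1)$ in norm.

Now restrict to even functions. The eigenvalue $3$ of the $T_i$ contributes $n$ dimensions, and their eigenvalue $1$ contributes the span of the $\partial U$. Therefore the form $I_\tau''(U)$ on $E_\theta$ is uniformly nondegenerate, with index $\ind\omega+n$.

We also have $\|I_\tau''(U+w)-I_\tau''(U)\|\le C\|w\|^{p-1}+C\|w\|$. By the contraction principle, there is exactly one $w=w(\theta)\in E_\theta$ with $\|w\|\le\eta$ and $\nabla I_\tau(U+w)\perp E_\theta$. It is $C^1$ in $\theta$, and $\|w\|\le C\Lambda$ by Lemma \ref{l:exp}. The critical points of $I_\tau$ in $\overline\cN$ correspond to those of the $C^2$ function $\Phi(\theta)=I_\tau(U_\theta+w(\theta))$.

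Differentiating the relation $w\in E_\theta$, we find that the component of $\partial w$ orthogonal to $E_\theta$ is $O(\tau^{-1/2}\Lambda)$. Since $\|\nabla I_\tau(U+w)\|\le C\Lambda$, Lemma \ref{l:exp} gives
\begin{align*}
\partial\Phi&=\langle\nabla I_\tau(U+w),\partial U\rangle+O(\tau^{-1/2}\Lambda^2)\\
&=\partial(I_\tau(U))+O(\tau^{-1/2}\Lambda^2)=\tfrac S4\tau(\partial\Psi+o(1)).
\end{align*}
This proves the last assertion, and that $\nabla I_\tau\ne0$ on $\partial\cN$. It also shows that $\nabla\Phi$ and $\nabla\Psi$ have the same degree on $\cO$.

Fix $\tau$, and choose a small permutation invariant function $g$ such that $\Phi+g$ is Morse. The gradient of $u\mapsto g(\theta(u))$ lies in the span of the $\partial U_\theta$. So it is a compact perturbation, and it does not change the degree. The critical points of $I_\tau+g\circ\theta$ correspond to the orbits of critical points of $\Phi+g$. They are nondegenerate, and their index exceeds that for $\Phi+g$ by $\ind\omega+n$. Hence
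\[
\deg(\nabla I_\tau,\cN,0)=(-1)^{\ind\omega+n}\deg(\nabla\Psi,\cO,0)\Big/\prod_zm_z!\,.
\]
The variables in $\Psi$ are separated. The $\vec s$ variables contribute $1$, each $\xi_y$ contributes $(-1)^{4-\ind(K,y)}$, and each $z$ contributes $m_z!\,\chi_{m_z}$. This gives \eqref{e:loc}.
\end{proof}

\section{Proof of Theorems}

\begin{proof}[\bf Proof of Theorem \ref{t:en}]
Otherwise there is a sequence of solutions with $\tau\to0$ and $\|u\|\to\infty$. Then $\max u\to\infty$, and Proposition \ref{p:bd} gives a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:co}]
By Proposition \ref{p:class}, solutions with $\tau=0$ cannot blow up. They also satisfy $\max u\ge(2/\max K)^{1/2}$. Compactness follows from elliptic estimates and the maximum principle.

Suppose that all solutions are nondegenerate. Then they are finite in number. Consider the finitely many types with $m_z\le1+16b_z(\omega)^4/q_1(Q_z)^2$ for all $z$, including the types without bubbles. For small $\eta$ and $\tau$, their sets $\cN$ are disjoint. Indeed, the type is determined by the weak limit of $U_\theta$ and the atoms of the limit of $U_\theta^4\,dx$.

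For small $\tau$, these sets contain all critical points of $I_\tau$. To see this, take a sequence of critical points with $\tau\to0$. If it is uniformly bounded, a subsequence converges to some $\omega$, and so enters the set $\cN$ of a type without bubbles. Otherwise Proposition \ref{p:class} and Lemma \ref{l:cl} give $\|u-U_\theta\|\to0$ for one of our types, with $\theta\to\theta^*\in\Theta$. Proposition \ref{p:deg}, applied with a larger $\cO$ containing $\theta^*$, shows that $\theta^*$ is a critical point of $\Psi$. Hence $u\in\cN$ eventually.

For fixed $\tau\in(0,1)$, the degree of $\nabla I_\tau$ on a large ball is $0$. Indeed, consider $Lu=Ku_+^p+\lambda$ with $\lambda\ge0$. Integrating over $S^4$ shows that there is no solution for large $\lambda$. For bounded $\lambda$, the solutions are uniformly bounded. This follows by rescaling, because $-\Delta V=V^p$ has no positive solution in $\R^4$ for $1<p<3$ \cite{GS}.

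So the numbers \eqref{e:loc} add up to $0$. The types with $\omega=0$ contribute $\cI(K)\prod_zP_z(0)$. Those with a given $\omega\ne0$ contribute $(-1)^{\ind\omega}\prod_zP_z(\omega)$. This is \eqref{e:count}.

It remains to prove density. Condition $(\mathbf N)$ is dense, as shown in the next proof, so let $K$ satisfy it. Fix a closed ball $O\subset S^4_+$ without critical points of $K$. Small $C^2$ functions $f$ supported in $O$ do not change the data in $(\mathbf N)$. For positive $u\in C^0(\overline{S^4_+})$, put
\[
\mathcal F(u,f)=u-L^{-1}((K+f)u^3).
\]
For $z\in\cZ$ and $c\in\R$, both $\mathcal F$ and $(\mathcal F,u(z)-c)$ are submersions at their zeros. Indeed, the range of the differential is closed. A functional annihilating it gives an integrable function $\phi$ such that $L\phi-3(K+f)u^2\phi$ is a multiple of the Dirac mass at $z$, and $\phi=0$ in $O$. By unique continuation $\phi=0$, and so the functional is zero.

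In the variable $u$, these maps are Fredholm of index $0$ and $-1$ respectively. By Lemma \ref{l:cl}(iii), only countably many values $c$ of $u(z)$ produce resonance. The Sard--Smale theorem \cite{Sm} therefore gives a residual set of $f$ for which all solutions are nondegenerate and avoid these values.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:ex}]
Condition $(\mathbf N)$ is open because the resonant set is closed. For density, first make $K$ and $K_1$ Morse, with $\partial_\nu K\ne0$ at the critical points of $K_1$. Adding $\varepsilon x_5$ times a cutoff near $z$ moves $b_z(0)$ and leaves $Q_z$ fixed. So nonresonance can be achieved, by Lemma \ref{l:cl}(iii). Adding $\varepsilon K(y)^2|x-y|^2$ times a cutoff near each $y\in\cY$ shifts every $M(Y)$ by $-\frac83\varepsilon\,\mathrm{Id}$. So $\rho(Y)\ne0$ can be achieved too.

Now assume $(\mathbf N)$, and suppose that (1) has no solution. Then the other hypotheses of Theorem \ref{t:co} hold trivially, and the left side of \eqref{e:count} is $0$. Hence $\cI(K)\prod_zP_z(0)=0$.
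\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:P} and Corollary \ref{c:ex}]
Part (i) follows from Lemma \ref{l:cl}(i).

In (ii), that lemma gives $m\le2$. For $m=1$, the system $(E_0)$ has no solution. The only critical point of $F_1$ is $(1/b,0)$, and it has index $k$. So $\chi_1=(-1)^k$.

For $m=2$, the system $(E_t)$ says that $s_1=s_2=s$ and $\xi_1=-\xi_2=\xi$, where $\xi$ is an eigenvector for some $q_j$ and
\[
s=2\sqrt{q_j}\,|\xi|^2,\qquad s\big(b-\tfrac12\sqrt{q_j}\big)=t .
\]
Thus $(b,Q)$ is nonresonant, and critical points correspond to the eigenvalues $q_j<4b^2$. By Lemma \ref{l:cl}(ii), we may assume that the eigenvalues are simple. There is then one orbit of critical points for each $j\le l$. Writing $\xi_1=\zeta+\xi$ and $\xi_2=\zeta-\xi$, we have
\[
F_2=b(s_1+s_2)-\log(s_1s_2)-Q\zeta\cdot\zeta-Q\xi\cdot\xi-\frac{s_1s_2}{4|\xi|^2}.
\]
The variable $\zeta$ contributes $k$ to the index. In the direction of another eigenvector, with eigenvalue $q$, the second derivative in $\xi$ is $2(q_j-q)$. These directions contribute $k-j$. In $|\xi|$ there is a nondegenerate maximum. It leaves the strictly convex function $b(s_1+s_2)-\log(s_1s_2)-\sqrt{q_js_1s_2}$.

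The index is therefore $2k-j+1$, and $\chi_2=\sum_{j\le l}(-1)^{j+1}=\frac12(1-(-1)^l)$. This proves (ii). The corollary follows from (ii) and Theorem \ref{t:ex}, because $4b_z(0)^2=\beta_z/K(z)$.

For (iii), let $\xi'$ denote the components of the $\xi_i$ in the negative eigenspace of $Q$. The corresponding part of $\nabla F_m$ is a positive definite matrix applied to $\xi'$. So the degree is that of the restriction of $F_m$ to configurations on the positive eigenline.

On each of the $m!$ orderings, this restriction is strictly concave in $\xi$. Its maximum is
\[
b\sum s_i-W(s)-\sum\log s_i,\qquad0\le W(s)\le C_{m,Q}\sum s_i .
\]
The upper bound on $W$ comes from testing with equally spaced points at mutual distance $(\sum s_i)^{1/2}$. For $b>C_{m,Q}$, this function of $s$ is proper and bounded below on $(0,\infty)^m$. Its critical set is compact, so its gradient has degree $1$. The $\xi$ variables contribute $(-1)^m$. Hence $\chi_m=(-1)^m$.
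\end{proof}

\end{document}
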